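\documentclass[a4paper,10pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\brak}[1]{\langle#1\rangle}
\newcommand{\pot}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
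\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Uniqueness by Kraichnan Noise in First-Order Mean Field Games]{Restoration of Uniqueness in First-Order Mean Field Games by Kraichnan Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{mean field games, common noise, regularization by noise, Kraichnan's model, anomalous regularization}

\begin{document}

\begin{abstract}
We study first-order mean field games on the torus of dimension $d\geq2$, in which all players are advected by the same Gaussian velocity field of Kraichnan type. There is no idiosyncratic noise and no monotonicity. If the H\"older exponent of the field is small, we prove existence and uniqueness in law of the equilibrium for every noise intensity, every horizon, every atomless initial distribution and a general class of Lipschitz Hamiltonians. The costs need only be measurable in the distribution of the players. If they are Lipschitz in it, the equilibrium is pathwise unique, adapted to the noise and of feedback form. The proof rests on anomalous regularization, which places the optimal feedback in the Cameron--Martin space of the noise.\\[1ex]
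\noindent\textbf{MSC (2020):} 49N80, 91A16, 60H50, 60H15.
\end{abstract}

\maketitle

\section{Introduction}

Mean field games were introduced by Lasry and Lions \cite{LL} and by Huang, Malham\'e and Caines \cite{HMC} to describe Nash equilibria of very large populations. In a \emph{first-order} game, each player follows $\dot X_t=a_t$ and chooses the control $a$ so as to minimize
\begin{equation}\label{eq:cost}
\int_0^T L(X_t,a_t,m_t)\dd t+G(X_T,m_T),
\end{equation}
where $m_t$ is the distribution of the population. If $H$ is the Hamiltonian associated with $L$, equilibria are described by the forward-backward system
\begin{equation}\label{eq:mfg}
-\partial_tu+H(x,\nabla u,m)=0,\qquad \partial_tm-\nabla\cdot\big(m\,D_pH(x,\nabla u,m)\big)=0,
\end{equation}
with $m_0$ given and $u_T=G(\cdot,m_T)$. Even for smooth data, $\nabla u$ develops shocks. More seriously, uniqueness is known essentially only under monotonicity or smallness conditions, and it fails in simple examples; see \cite{BF} and Remark \ref{rem:nonoise}.

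In finite dimension, a nondegenerate noise restores uniqueness for forward-backward systems \cite{D02,DG}. The state variable of \eqref{eq:mfg} is the measure $m$, so the analogous perturbation is a \emph{common noise}, which acts on all players at once and makes $m$ random. Whether such a noise can replace monotonicity is a basic question of the theory. The usual choice, a Brownian translation of the whole population \cite{CDL,CSS}, is too degenerate: in translation invariant games it is removed by a change of frame \cite{LW}. Positive answers have been obtained in the following situations.
\begin{itemize}
\item[i)] The equilibria live in a finite-dimensional space, as in linear-quadratic games \cite{FT} and finite state games \cite{BCCD}.
\item[ii)] The system is forced by an infinite-dimensional Ornstein--Uhlenbeck process \cite{D19}. This noise destroys the mean field structure.
\item[iii)] The players move on the real line. Delarue and Ouknine \cite{DO} restore uniqueness for first-order games while keeping the mean field structure. They assume a quadratic Lagrangian and costs that are convex in $x$, with bounded Lipschitz derivatives.
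\end{itemize}
The noise in iii) is built from quantile functions \cite{DH}, and for this reason \cite{DO} leaves the case $d\geq2$ open. A diffusion on measures in dimension $d\geq2$ has since been used for mean field control problems \cite{DMS}, but that work does not treat games.

Here we give a positive answer for first-order games in every dimension $d\geq2$. The noise comes from Kraichnan's model of turbulent advection \cite{Kr}. On the torus $\T^d$, let $W$ be the centered Gaussian vector field with covariance
\begin{equation}\label{eq:noise}
\EE[W_t(x)\otimes W_{t'}(y)]=(t\wedge t')\,Q(x-y)I_d,\qquad
Q(z)=\sum_{\xi\in\Z^d}q(\xi)e^{i\xi\cdot z},\quad q(\xi)=\frac{\eps^2}{(1+|\xi|^2)^{d/2+\alpha}}.
\end{equation}
The parameter $\eps>0$ is the intensity, and $\alpha\in(0,1)$ is the threshold H\"older exponent in space. The players follow
\begin{equation}\label{eq:sde}
\dd X_t=a_t\dd t+\dd W_t(X_t),
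\end{equation}
with the same $W$ for all of them. If they use a feedback $a_t=b_t(X_t)$, their distribution formally solves the inviscid Stratonovich equation $\dd m+\nabla\cdot(bm)\dd t+\nabla\cdot(m\circ\dd W)=0$. Our results are summarized below; Theorems \ref{thm:main1} and \ref{thm:main2} give the precise versions.

\begin{theorem}[Informal statement]\label{thm:informal}
Let $d\geq2$ and let $\alpha>0$ be small, depending only on $d$. Let $\eps>0$ and $T>0$ be arbitrary. Suppose that $m_0$ has no atoms, that $H$ and $G$ are smooth in $(x,p)$, and that $H$ is convex and Lipschitz in $p$.
\begin{itemize}
\item[a)] If $H$ and $G$ are measurable in $m$, the game \eqref{eq:cost}, \eqref{eq:sde} has an equilibrium, which is unique in law. The value function is of class $C^1$ at almost every time.
\item[b)] If $H$ and $G$ are Lipschitz in $m$ for a negative Sobolev norm, the equilibrium is pathwise unique and adapted to $W$. The optimal control is a deterministic function of $(t,X_t,m_t)$.
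\end{itemize}
\end{theorem}

The key ingredient is the \emph{anomalous regularization} found by Galeati, Grotto and Maurelli \cite{GGM}, following Coghi and Maurelli \cite{CM}. They showed that negative Sobolev norms of a scalar $\rho$ advected by rough Kraichnan noise are governed by a deterministic flux function in Fourier space, which is negative at high frequencies. As a result,
\begin{equation}\label{eq:ggm}
\frac{\mathrm d}{\mathrm dt}\EE\|\rho_t\|_{H^{-\beta}}^2+\kappa\,\EE\|\rho_t\|_{H^{1-\alpha-\beta}}^2\leq C\,\EE\|\rho_t\|_{H^{-\beta}}^2,
\end{equation}
although the equation has no viscosity. In \cite{GGM} the noise is divergence free on $\R^d$, the norms are homogeneous and $0<\beta<d/2$. Related estimates for compressible noise and on the torus are in \cite{DGP} and \cite{Ro}.

For the noise \eqref{eq:noise} we find that the flux is negative for $1<\beta<d/2+1-\alpha$. We apply the dual of \eqref{eq:ggm}, near the top of this range, to the stochastic Hamilton--Jacobi equation. It gives $\nabla u$ almost $d/2+1-2\alpha$ derivatives in $L^2$, in the mean square sense in time. For small $\alpha$ this exceeds $d/2+\alpha$, the regularity of the Cameron--Martin space of $W$. The optimal feedback can therefore be absorbed into the common noise by Girsanov's theorem. After this change of measure $m$ no longer depends on $u$, and the game reduces to one backward equation with a subquadratic nonlinearity.

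Decoupling a forward-backward system by a change of measure is classical in finite dimension. Marx \cite{Marx} used Girsanov's theorem for a Gaussian vector field to solve McKean--Vlasov equations on the line. There the drift is given and is assumed to be regular. In a game the drift is an unknown, and in a first-order game no parabolic term is available to regularize it.

\begin{remark}[Scope]
Since $W$ is not Lipschitz, \eqref{eq:sde} is understood in the weak sense, and the noise does not determine the individual paths. This is the spontaneous stochasticity analyzed by Le Jan and Raimond \cite{LR}. Our uniqueness statements concern the population and the value function. The Lipschitz condition on $H$, familiar from \cite{CDLL}, means that speeds are bounded. Quadratic Hamiltonians are not covered, and we have not optimized the range of $\alpha$; see Section \ref{sec:remarks}.
\end{remark}

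\subsection*{Outline of the paper}
Section \ref{sec:prelim} defines equilibria and studies pairs of trajectories. Section \ref{sec:flux} treats the flux function. Sections \ref{sec:linear} and \ref{sec:HJ} solve the linear and the nonlinear backward equations. The main theorems are stated and proved in Section \ref{sec:main}, and their hypotheses are discussed in Section \ref{sec:remarks}.

\subsection*{Notation}
\begin{itemize}[leftmargin=6mm]
\item Throughout, $d\geq2$, $\eps>0$, $T>0$ and
\begin{equation}\label{eq:exponents}
0<\alpha\leq\frac1{500d^2},\qquad r=\frac d2+\alpha,\qquad s=\frac d2+1-2\alpha .
\end{equation}
\item The torus $\T^d=(\R/2\pi\Z)^d$ carries the normalized Lebesgue measure, and $|z|$ is the distance from $z$ to $0$. The space $\cP$ of probability measures on $\T^d$ carries the weak topology.
\item We write $\brak\xi=(1+|\xi|^2)^{1/2}$ and $\|f\|_\beta^2=\sum_\xi\brak\xi^{2\beta}|\hat f(\xi)|^2$ for the norm of $H^\beta$. The inner product is $(\cdot,\cdot)_\beta$, and $\brak{\cdot,\cdot}$ is the duality pairing. For a sequence $Z=(Z^k)_k$ we set $\|Z\|_\beta^2=\sum_k\|Z^k\|_\beta^2$. The projection on frequencies $|\xi|\leq n$ is $\Pi_n$.
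\item We freely use interpolation of Sobolev and H\"older norms, the embedding $H^{d/2+\gamma}\subset C^\gamma$ for noninteger $\gamma>0$, and the fact that $H^\beta$ is an algebra for $\beta>d/2$.
\item $\EE_t$ is the conditional expectation given $\cF_t$. For a progressive process $Y\geq0$ on an interval $[t_0,t_1]$, we put
\[
\pot Y_p=\sup_{t\in[t_0,t_1]}\esssup\Big(\EE_t\int_t^{t_1}Y_{t'}^p\dd t'\Big)^{1/p}.
\]
\item Constants $C$ may depend on $d,\alpha,\eps,T$, on Sobolev indices and on the bounds assumed for $H$ and $G$. They never depend on the probability space or on the flow $m$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{The noise and changes of measure}

The Cameron--Martin space of $W$ is $\cH=H^r(\T^d;\R^d)$, with norm $\eps^{-1}\|\cdot\|_r$. Let $(\sigma_k)_k$ be its real trigonometric orthonormal basis. Then
\begin{equation}\label{eq:sigma}
\sum_k\sigma_k(x)\otimes\sigma_k(y)=Q(x-y)I_d,\qquad\sum_k\|\sigma_k\|_{L^\infty}^2<\infty .
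\end{equation}
We set $c=Q(0)$ and $\Gamma(z)=Q(0)-Q(z)=\sum_\xi q(\xi)(1-\cos\xi\cdot z)$. Keeping only the frequencies of order $|z|^{-1}$ gives $\Gamma(z)\geq C^{-1}|z|^{2\alpha}$.

A \emph{basis} is a filtered probability space $(\Omega,(\cF_t)_{t\leq T},\PP)$, satisfying the usual conditions, with a sequence $(W^k)_k$ of independent $(\cF_t)$-Brownian motions. We put $W=\sum_k\sigma_kW^k$. The \emph{canonical basis} is the path space of $(W^k)_k$ with its completed natural filtration. We need the following standard facts about BMO martingales, see \cite{Ka}.

\begin{lemma}\label{lem:bmo}
Let $Y\geq0$ be progressive on $[t_0,t_1]$.
\begin{itemize}
\item[i)] For $n\geq1$ and every continuous adapted process $V\geq0$,
\[
\EE_t\Big(\int_t^{t_1}Y\dd t'\Big)^n\leq n!\,\pot Y_1^n,\qquad
\EE_t\int_t^{t_1}VY\dd t'\leq\pot Y_1\,\EE_t\sup_{[t,t_1]}V .
\]
\item[ii)] Let $h$ be progressive with values in $\cH$, extended by zero outside $[t_0,t_1]$, with $\pot{\|h\|_\cH}_4<\infty$. Then
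\[
\dd\PP^h=\exp\Big(\sum_k\int(h,\sigma_k)_\cH\dd W^k-\frac12\int\|h\|_\cH^2\dd t\Big)\dd\PP,\qquad W^h=W-\int_0^\cdot h\dd t
\]
define a new basis. If $\pot Y_p$ is finite under $\PP$, it is finite under $\PP^h$.
\end{itemize}
\end{lemma}

\begin{proof}
For the first inequality, write the power as $n!$ times an integral over a simplex and condition successively. The bound defining $\pot Y_1$ extends to stopping times by right continuity. Applying it at the first time after $t$ at which $V$ exceeds $v$, and integrating in $v$, gives the second inequality.

For any $\lambda,\delta>0$ we have $\lambda\|h\|_\cH^2\leq\delta\|h\|_\cH^4+C_{\lambda,\delta}$. By i), $\EE_t\exp(\lambda\int_t^{t_1}\|h\|_\cH^2)$ is then bounded for every $\lambda$. Hence Novikov's condition holds, and by the Cauchy--Schwarz inequality the density process $\mathcal E$ has $\EE_t(\mathcal E_{t_1}/\mathcal E_t)^2$ bounded. The last claim follows from this bound and from i), applied to $Y^p$ with $n=2$.
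\end{proof}

\subsection{Trajectories and equilibria}

\begin{assumption}\label{ass}
The functions $H:\T^d\times\R^d\times\cP\to\R$ and $G:\T^d\times\cP\to\R$ are Borel and smooth in $(x,p)$, and $H$ is convex in $p$. The functions $G(x,m)$, $H(x,0,m)$, $D_pH(x,p,m)$ and each of their derivatives in $(x,p)$ are bounded, uniformly in $(x,p,m)$.
\end{assumption}

This assumption is in force from now on. An example is $H=v(x,m)\sqrt{1+|p|^2}-F(x,m)$, where $v\geq0$ is a speed limit that may depend on congestion. The Lagrangian is $L(x,a,m)=\sup_p\{-a\cdot p-H(x,p,m)\}$. It is bounded below and equals $+\infty$ for $|a|>\|D_pH\|_{L^\infty}$, so only bounded controls matter. By convexity,
\begin{equation}\label{eq:fenchel}
L(x,a,m)+a\cdot p+H(x,p,m)\geq0,\quad\text{with equality if and only if }a=-D_pH(x,p,m).
\end{equation}

An \emph{extension} of a basis is a filtered probability space $(\bar\Omega,(\bar\cF_t),\bar\PP)$ with a measure preserving map to $\Omega$, through which $\cF_t\subset\bar\cF_t$, such that every $(\cF_t)$-martingale is an $(\bar\cF_t)$-martingale. The last requirement is the compatibility condition of \cite{CDL}. It is equivalent to the conditional independence of $\bar\cF_t$ and $\cF_T$ given $\cF_t$. One should think of $\cF_t$ as the public information and of $\bar\cF_t$ as the information of one player.

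\begin{definition}
A \emph{trajectory} from $(t_0,\mu)\in[0,T]\times\cP$ consists of an extension, a bounded progressive control $a$ and a continuous adapted process $X$ on it, such that $X_{t_0}$ has law $\mu$ and is independent of $\cF_T$, and
\[
\dd X_t=a_t\dd t+\sum_k\sigma_k(X_t)\dd W^k_t,\qquad t\in[t_0,T].
\]
Its \emph{conditional law} is $\mu_t=\mathrm{Law}(X_t\mid\cF_t)$. The trajectory is \emph{free} if $a=0$.
\end{definition}

\begin{definition}
A \emph{flow} on a basis is a continuous adapted process $m$ with values in $\cP$. It is an \emph{equilibrium} from $m_0\in\cP$ if it is the conditional law of a trajectory from $(0,m_0)$ that minimizes the expectation of \eqref{eq:cost} among all trajectories from $(0,m_0)$.
\end{definition}

The filtration is allowed to be larger than that of $W$, so players may coordinate on additional public signals.

A trajectory is encoded by the conditional distribution of the path $(X,\int a\dd t)$ given $\cF_T$. Compatibility says that the restriction of this kernel to times $\leq t$ is $\cF_t$-measurable, and conversely every kernel with this property defines an extension. This has three consequences.
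\begin{itemize}
\item[(K1)] The conditional law equals $\mathrm{Law}(X_t\mid\cF_T)$ and is a flow.
\item[(K2)] Multiplying kernels, we can realize any two trajectories on one extension, conditionally independently given $\cF_T$.
\item[(K3)] The kernel is unchanged when $\PP$ is replaced by $\PP^h$. A trajectory with control $a$ for $(\PP,W)$ is thus a trajectory with control $a+h(X)$ for $(\PP^h,W^h)$, with the same conditional law, whenever $h$ is also bounded.
\end{itemize}

\begin{lemma}\label{lem:exist}
Let $b_t(\omega,x)$ be bounded, progressive and continuous in $x$. From every $(t_0,\mu)$ there is a trajectory with $a_t=b_t(X_t)$.
\end{lemma}

\begin{proof}
We follow Jacod and M\'emin \cite{JM1}. Adjoin an independent initial point, and let $X^n$ be the Euler scheme in which the space argument of the coefficients is frozen on intervals of length $1/n$. Since $\EE|X^n_t-X^n_{t'}|^4\leq C|t-t'|^2$, the sequence is tight. By \cite{JM2}, a subsequence converges stably. That is, there is a probability $\bar\PP$ on the product of $\Omega$ with path space such that $\EE\Phi(\omega,X^n)\to\bar\EE\Phi(\omega,X)$ for all bounded measurable $\Phi$ that are continuous in the path.

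Take for $\Phi$ the increment after time $t$ of a bounded $(\cF_t)$-martingale, multiplied by a functional of $(\omega,X)$ up to time $t$. This shows that $\bar\PP$ is an extension. The drift integral is continuous in the path. The stochastic integral is approximated in $L^2$ by Riemann sums involving finitely many $k$, uniformly as $n\to\infty$, by \eqref{eq:sigma} and the moment bound. These sums are continuous in the path, so the equation passes to the limit.
\end{proof}

\subsection{The two-point motion}

The next result is the place where we use the absence of atoms. The use of the two-point motion to identify conditional laws goes back to \cite{LR}.

\begin{proposition}\label{prop:twopoint}
Let $\mu\in\cP$ be atomless.
\begin{itemize}
\item[i)] The conditional law of a trajectory from $(t_0,\mu)$ with $|a|\leq A$ satisfies
\[
\EE\int_{t_0}^T\|\mu_t\|_{1+\alpha-s}^2\dd t\leq C_A .
\]
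\item[ii)] All free trajectories from $(t_0,\mu)$ have the same conditional law $S_{t_0,t}\mu$. It is an adapted functional of $W_\cdot-W_{t_0}$, and this functional does not depend on the basis.
\end{itemize}
\end{proposition}

\begin{proof}
Let $X,X'$ be conditionally independent trajectories from $(t_0,\mu)$, with controls bounded by $A$, and put $z=X-X'$. Then $z_{t_0}\neq0$ almost surely. For smooth $\varphi$, the drift of $\varphi(z)$ is
\[
\mathcal L\varphi=\Gamma\Delta\varphi+(a-a')\cdot\nabla\varphi .
\]
Choose $\varphi_1,\varphi_2$ smooth on $\T^d\setminus\{0\}$, with $\varphi_1=-\log|z|-|z|^{1/2}$ and $\varphi_2=|z|$ near $0$. Since $d\geq2$ and $\alpha<1/4$,
\[
\mathcal L\varphi_1\leq-C^{-1}|z|^{2\alpha-3/2}+C_A|z|^{-1}\leq C_A,\qquad
\mathcal L\varphi_2\geq C^{-1}|z|^{2\alpha-1}-C_A .
\]
Up to the hitting time of $0$, the process $\varphi_1(z_t)-C_At$ is a local supermartingale bounded below. It cannot tend to $+\infty$, so $z$ never hits $0$. As $\varphi_2$ is bounded, the second inequality then gives $\bar\EE\int|z_t|^{2\alpha-1}\dd t\leq C_A$.

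Now let $X'$ be a copy of $X$. Since $1+\alpha-s=3\alpha-d/2$, we have $\EE\|\mu_t\|^2_{1+\alpha-s}=\bar\EE J(z_t)$ for a Bessel kernel $0\leq J(z)\leq C|z|^{-6\alpha}$. This proves i).

If $X$ and $X'$ are free, the pair solves the martingale problem with diffusion matrix
\[
\begin{pmatrix}Q(0)&Q(z)\\Q(z)&Q(0)\end{pmatrix}\otimes I_d .
\]
This matrix is continuous, and it is positive definite for $z\neq0$. By the uniqueness theorem of Stroock and Varadhan for continuous elliptic coefficients and localization \cite{SV}, the law of the pair is determined until $z$ hits $0$, hence for all times. Therefore
$\EE[\brak{\varphi,\mu_t}\brak{\varphi,\mu'_t}]=\bar\EE[\varphi(X_t)\varphi(X'_t)]$
does not depend on the choice of the two free trajectories. Expanding the square gives $\EE\brak{\varphi,\mu_t-\mu_t'}^2=0$.

Finally, Lemma \ref{lem:exist} gives a free trajectory on the canonical basis of $W_\cdot-W_{t_0}$. Composing its kernel with the noise produces a free trajectory on any basis, and ii) follows.
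\end{proof}

\section{Flux functions and coercivity}\label{sec:flux}

Define $\cB\rho=(\cB_k\rho)_k$ by $\cB_k\rho=-\nabla\cdot(\sigma_k\rho)$. Its adjoint is $\cB^*Z=\sum_k\sigma_k\cdot\nabla Z^k$. The continuity equation driven by $W$ has the It\^o form $\dd\rho=\frac c2\Delta\rho\dd t+\sum_k\cB_k\rho\dd W^k$, so the drift of $\|\rho\|_{-\beta}^2$ is $\|\cB\rho\|_{-\beta}^2-c\|\nabla\rho\|_{-\beta}^2$. By \eqref{eq:sigma},
\[
\sum_k|\widehat{\cB_k\rho}(\eta)|^2=|\eta|^2\sum_\xi q(\xi-\eta)|\hat\rho(\xi)|^2 .
\]
Consequently
\begin{equation}\label{eq:fluxbalance}
\|\cB\rho\|_{-\beta}^2\leq c\|\rho\|_{1-\beta}^2+\sum_\xi F_\beta(\xi)|\hat\rho(\xi)|^2,\qquad
F_\beta(\xi):=\sum_\eta q(\xi-\eta)\big(\brak\eta^{2-2\beta}-\brak\xi^{2-2\beta}\big).
\end{equation}
This is the analogue of the flux function of \cite{GGM}. Its sign can be found by the inversion argument used for fractional Hardy inequalities, see \cite{FS}.

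\begin{proposition}\label{prop:flux}
For $1<\beta<d/2+1$, the quantity $|\xi|^{2\beta-2+2\alpha}F_\beta(\xi)$ has a finite limit as $|\xi|\to\infty$. The limit is strictly negative if $\beta<d/2+1-\alpha$.
\end{proposition}

\begin{proof}
Put $\gamma=2\beta-2\in(0,d)$, $\lambda=|\xi|$ and $e=\xi/\lambda$. Then
\[
\lambda^{\gamma+2\alpha}F_\beta(\xi)=\frac{\eps^2}{\lambda^{d}}\sum_{y\in\lambda^{-1}\Z^d}
\frac{(\lambda^{-2}+|y|^2)^{-\gamma/2}-(\lambda^{-2}+1)^{-\gamma/2}}{(\lambda^{-2}+|y-e|^2)^{d/2+\alpha}} .
\]
View this as the integral of a step function, and rotate so that $e$ is a fixed unit vector. The step functions are dominated by
\[
C|y|^{-\gamma}\mathbf 1_{|y|\leq2}+C|y-e|^{-d-2\alpha}\min\{1,|y-e|\},
\]
which is integrable because $\gamma<d$ and $\alpha<1/2$. The limit is therefore $\eps^2$ times
\[
\int_{\R^d}\frac{|y|^{-\gamma}-1}{|y-e|^{d+2\alpha}}\dd y
=\int_{|y|<1}\frac{(|y|^{-\gamma}-1)(1-|y|^{\gamma+2\alpha-d})}{|y-e|^{d+2\alpha}}\dd y .
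\]
Here we substituted $y\mapsto y/|y|^2$ in the region $|y|>1$. The last integrand is negative when $\gamma<d-2\alpha$.
\end{proof}

We now turn this into coercivity for the forward and the backward equations. Set
\[
\sD_\beta(u,Z)=\|u\|_{\beta+1-\alpha}+\|Z\|_{\beta-\alpha}.
\]

\begin{proposition}\label{prop:coercive}
For $1<\beta<d/2+1$, the operators $\cB:H^{1-\beta}\to\ell^2(H^{-\beta})$ and $\cB^*:\ell^2(H^\beta)\to H^{\beta-1}$ are bounded. For $1<\beta\leq s$ there is $\kappa>0$ such that, for all $\rho\in H^{1-\beta}$, $u\in H^{\beta+1}$ and $Z\in\ell^2(H^\beta)$,
\begin{align}
c\|\nabla\rho\|_{-\beta}^2-\|\cB\rho\|_{-\beta}^2&\geq\kappa\|\rho\|_{1-\alpha-\beta}^2-C\|\rho\|_{-\beta}^2,\label{eq:fcoer}\\
c\|\nabla u\|_\beta^2-2(u,\cB^*Z)_\beta+\|Z\|_\beta^2&\geq\kappa\,\sD_\beta(u,Z)^2-C\|u\|_\beta^2.\label{eq:bcoer}
\end{align}
\end{proposition}

\begin{proof}
Boundedness and \eqref{eq:fcoer} follow from \eqref{eq:fluxbalance} and Proposition \ref{prop:flux}. For \eqref{eq:bcoer}, put $\rho=(1-\Delta)^\beta u$ and $Y=(1-\Delta)^{-\beta}\cB\rho$. Then $(u,\cB^*Z)_\beta=(Y,Z)_\beta$, so the left-hand side equals
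\[
c\|\nabla\rho\|_{-\beta}^2-\|\cB\rho\|_{-\beta}^2+\|Z-Y\|_\beta^2\geq\kappa\|u\|_{\beta+1-\alpha}^2-C\|u\|_\beta^2+\|Z-Y\|_\beta^2 .
\]
By boundedness of $\cB$ at the index $\beta+\alpha$, we have $\|Y\|_{\beta-\alpha}=\|\cB\rho\|_{-\beta-\alpha}\leq C\|u\|_{\beta+1-\alpha}$. The claim follows after decreasing $\kappa$.
\end{proof}

The following commutator estimate is needed only for pathwise uniqueness.

\begin{lemma}\label{lem:comm}
Let $\beta=s-\alpha$, $h\in\cH$ and $\rho\in H^{1-\beta}$. Then
\[
|(\rho,\nabla\cdot(h\rho))_{-\beta}|\leq C\|h\|_\cH\|\rho\|_{-\beta}\|\rho\|_{1-\alpha-\beta}.
\]
\end{lemma}

\begin{proof}
By density we may take $\rho$ smooth. With $\Psi(\xi)=\xi\brak\xi^{-2\beta}$, symmetrization gives
\[
(\rho,\nabla\cdot(h\rho))_{-\beta}=\frac i2\sum_{\xi,\eta}\overline{\hat\rho(\xi)}\,\hat\rho(\eta)\,\big(\Psi(\xi)-\Psi(\eta)\big)\cdot\hat h(\xi-\eta).
\]
It suffices to treat $|\eta|\leq|\xi|$, where $|\Psi(\xi)-\Psi(\eta)|\leq C\brak\eta^{1-2\beta}|\xi-\eta|/\brak\xi$. By the Cauchy--Schwarz inequality, this part is at most
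\[
C\|h\|_r\|\rho\|_{-\beta}\Big(\sum_\xi\frac{|\hat\rho(\xi)|^2}{\brak\xi^{2}}\sum_{|\eta|\leq|\xi|}\brak\eta^{2-2\beta}\brak{\xi-\eta}^{2-2r}\Big)^{1/2}.
\]
Both $2\beta-2$ and $2r-2$ are smaller than $d$, so the inner sum is at most $C\brak\xi^{4-2\beta-2\alpha}$.
\end{proof}

\section{Regularization for the linear backward equation}\label{sec:linear}

On a basis and an interval $[t_0,t_1]\subset[0,T]$, we consider
\begin{equation}\label{eq:linear}
-\dd u=\Big(\frac c2\Delta u+\cB^*Z+f\Big)\dd t-\dd N,\qquad\dd[N,W^k]=Z^k\dd t,\qquad u_{t_1}=g .
\end{equation}
The Laplacian is only the It\^o corrector. In the energy balance it cancels at top order, and what remains is \eqref{eq:bcoer}.

\subsection{Well-posedness and smoothing}

\begin{definition}
The data are \emph{admissible} if $g$ is $\cF_{t_1}$-measurable and bounded in $H^s$, and $f$ is progressive with $\pot{\|f\|_{s-1/2}}_{3/2}<\infty$. A \emph{solution} of \eqref{eq:linear} is a progressive pair $(u,Z)$ with $u_{t_1}=g$ and
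\[
\tn{u,Z}:=\esssup_{t,\omega}\|u_t\|_s+\pot{\sD_s(u,Z)}_2<\infty,
\]
such that each Fourier coefficient $N^\xi$ of $N_t=u_t+\int_{t_0}^t(\frac c2\Delta u+\cB^*Z+f)\dd t'$ is a c\`adl\`ag local martingale with $\dd[N^\xi,W^k]=\hat Z^k(\xi)\dd t$.
\end{definition}

By right continuity, the bound on $\|u_t\|_s$ holds almost surely for all $t<t_1$. By Lemma \ref{lem:bmo}, each $N^\xi$ is a martingale with moments of all orders.

\begin{proposition}\label{prop:linear}
For admissible data, \eqref{eq:linear} has a unique solution, and
\begin{equation}\label{eq:linest}
\tn{u,Z}\leq C\big(\esssup\|g\|_s+\pot{\|f\|_{s-1/2}}_{3/2}\big).
\end{equation}
Moreover, for $1<\beta\leq s-\alpha$ and $t_0\leq t\leq\bar t\leq t_1$,
\begin{equation}\label{eq:energy}
\|u_t\|_\beta^2+\EE_t\int_t^{\bar t}\sD_\beta(u,Z)^2\dd t'\leq C\,\EE_t\Big[\|u_{\bar t}\|_\beta^2+\int_t^{\bar t}|(u,f)_\beta|\dd t'\Big].
\end{equation}
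\end{proposition}

\begin{proof}
\emph{Step 1: energy inequality and uniqueness.} Since $\|u\|_{s+1/2}\leq\|u\|_s^{1/3}\|u\|_{s+1-\alpha}^{2/3}$, H\"older's inequality gives
\begin{equation}\label{eq:pairing}
\EE_t\int_t^{t_1}\|u\|_{s+1/2}\|f\|_{s-1/2}\dd t'\leq\tn{u,Z}\,\pot{\|f\|_{s-1/2}}_{3/2}.
\end{equation}
By It\^o's formula, up to a martingale,
\[
\dd|\hat u(\xi)|^2=\Big(c|\xi|^2|\hat u(\xi)|^2-2\,\mathrm{Re}\,\overline{\hat u(\xi)}\big(\widehat{\cB^*Z}(\xi)+\hat f(\xi)\big)\Big)\dd t+\dd[N^\xi,\overline{N^\xi}].
\]
The last term dominates $\sum_k|\hat Z^k(\xi)|^2\dd t$. We multiply by $e^{\lambda t}\brak\xi^{2\beta}$, take conditional expectations and sum over $\xi$. For $\beta\leq s-\alpha$ all the series converge absolutely, by \eqref{eq:pairing} and because $\|u\|_{\beta+1}$ and $\|Z\|_\beta$ are square integrable. For $\lambda$ large, \eqref{eq:bcoer} yields \eqref{eq:energy}. Uniqueness follows by linearity.

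\emph{Step 2: existence.} Replace $\cB^*$, $g$, $f$ by $\Pi_n\cB^*$, $\Pi_ng$, $\mathbf 1_{\{\|f\|_{s-1/2}\leq n\}}\Pi_nf$. This is a finite-dimensional backward equation with a Lipschitz driver. It has a square integrable solution $(u^n,Z^n)$ by the usual contraction argument, which is valid in any filtration \cite[Section 5]{EPQ}. As the sums are now finite, Step 1 applies with $\beta=s$. It shows first that $\tn{u^n,Z^n}$ is finite, since the data are bounded. Together with \eqref{eq:pairing}, it then gives \eqref{eq:linest} uniformly in $n$.

Extract a weak limit $(u,Z)$ in $L^2(\Omega\times[t_0,t_1];H^{s+1-\alpha}\times\ell^2(H^{s-\alpha}))$. The terminal values $N^{n,\xi}_{t_1}$ then converge weakly in $L^2(\Omega)$. The value of a martingale at time $t$, and its integrand against $W^k$, are bounded linear functions of its terminal value. Hence a version of the limit is a solution. The bound \eqref{eq:linest} is convex and closed, so it passes to the limit.
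\end{proof}

\begin{lemma}\label{lem:smoothing}
Let $1<\beta\leq\beta'\leq s-\alpha$. If $f=0$ on $[t,t+\theta]\subset[t_0,t_1]$, then
\[
\|u_t\|_{\beta'}^2\leq C\theta^{-\frac{\beta'-\beta}{1-\alpha}}\,\EE_t\|u_{t+\theta}\|_\beta^2 .
\]
\end{lemma}

\begin{proof}
Suppose that $\beta'=\beta+\lambda(1-\alpha)$ with $\lambda\leq1$. Average \eqref{eq:energy} at the index $\beta'$ over $\bar t\in[t,t+\theta]$ and interpolate:
\[
\|u_t\|_{\beta'}^2\leq C\Big(\frac1\theta\EE_t\int_t^{t+\theta}\|u\|_\beta^2\dd t'\Big)^{1-\lambda}\Big(\frac1\theta\EE_t\int_t^{t+\theta}\|u\|_{\beta+1-\alpha}^2\dd t'\Big)^{\lambda}.
\]
By \eqref{eq:energy} at the index $\beta$, this is at most $C\theta^{-\lambda}\EE_t\|u_{t+\theta}\|_\beta^2$. In general, split $[\beta,\beta']$ and $[t,t+\theta]$ into $d$ equal parts and iterate.
\end{proof}

\subsection{Representation along trajectories and a H\"older estimate}

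Solutions are not regular enough for the It\^o--Wentzell formula. The regularity of conditional laws makes up for this.

\begin{lemma}\label{lem:duality}
Let $(u,Z)$ solve \eqref{eq:linear}, and let $(X,a)$ be a trajectory from $(t,\mu)$, with $t\in[t_0,t_1]$ and $\mu$ atomless. Then
\[
\brak{u_t,\mu}=\bar\EE\Big[g(X_{t_1})+\int_t^{t_1}\big(f-a\cdot\nabla u\big)(X)\dd t'\ \Big|\ \cF_t\Big].
\]
\end{lemma}

\begin{proof}
Apply the product rule to the finite sum $\Pi_nu(X)=\sum_{|\xi|\leq n}\hat u(\xi)e^{i\xi\cdot X}$. The Laplacians cancel, and the drift is
\[
\big(a\cdot\nabla\Pi_nu-\Pi_nf+R_n\big)(X),\qquad R_n=\cB^*\Pi_nZ-\Pi_n\cB^*Z .
\]
The local martingale part is a martingale, because $u$ is bounded and the drift is integrable. After conditioning, $R_n(X_{t'})$ becomes $\brak{R_n,\mu_{t'}}$. By Proposition \ref{prop:coercive}, $R_n\to0$ in $L^2(\Omega\times[t,t_1];H^{s-1-\alpha})$, so this term vanishes in the limit by Proposition \ref{prop:twopoint} i). The other terms converge by dominated convergence, since $u$, $\nabla u$ and $f$ take values in Sobolev spaces of index larger than $d/2$.
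\end{proof}

A free trajectory is a Brownian motion of variance $c$, by L\'evy's theorem. Suppose that $g=0$, that $f$ vanishes after time $t+2\theta$, and that $f$ vanishes on the open ball $B(x,R)$, where $R\geq0$. Letting $\mu\to\delta_x$ in Lemma \ref{lem:duality} and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:local}
|u_t(x)|\leq C\theta^{1/2}e^{-R^2/(C\theta)}\Big(\EE_t\int_t^{t_1}\|f\|_{L^\infty}^2\dd t'\Big)^{1/2}.
\end{equation}
This localization converts Lemma \ref{lem:smoothing} into an estimate in H\"older norms.

\begin{lemma}\label{lem:holder}
Let $(u,Z)$ solve \eqref{eq:linear} on $[t,t+\tau]$, with $\tau\leq1$ and $g=0$. Then
\[
\|u_t\|_{C^{1-4\alpha}}\leq C\tau^{1/8}I,\qquad I:=\Big(\EE_t\int_t^{t+\tau}\|f\|_{C^{3\alpha}}^4\dd t'\Big)^{1/4}.
\]
\end{lemma}

\begin{proof}
The supremum norm is controlled by \eqref{eq:local}. Fix $x,y$ with $0<\ell=|x-y|\leq1$. For $\theta=2^{-j}\tau$, $j\geq1$, let $u^\theta$ be the solution with source $f\mathbf 1_{[t+\theta,t+2\theta)}$. By \eqref{eq:local}, $u_t=\sum_\theta u^\theta_t$ uniformly. It is therefore enough to prove
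\begin{equation}\label{eq:dyadic}
|u^\theta_t(x)-u^\theta_t(y)|\leq C\ell^{1-4\alpha}\theta^{1/8}I .
\end{equation}
Note that $\EE_t\int_{t+\theta}^{t+2\theta}\|f\|_{C^{3\alpha}}^2\dd t'\leq\theta^{1/2}I^2$. If $\theta\leq\ell^2$, then \eqref{eq:local} with $R=0$ gives the bound $C\theta^{3/4}I\leq C\ell\theta^{1/4}I$.

If $\theta>\ell^2$, put $R=\theta^{1/2}\ell^{-2\alpha/d}\geq\ell$. Let $\chi$ be a standard cutoff, equal to $1$ on $B(x,2R)$ and supported in $B(x,3R)$; if $R\geq1$, take $\chi=1$. By \eqref{eq:local} at $x$ and at $y$, the source $(1-\chi)f$ contributes at most
\[
C\exp(-\ell^{-4\alpha/d}/C)\,\theta^{3/4}I\leq C\ell\theta^{3/4}I .
\]
Let $w$ be the contribution of $\chi f$. The Gagliardo formula for the $H^{2\alpha}$ norm gives $\|\chi f\|_{2\alpha}\leq CR^{d/2-2\alpha}\|f\|_{C^{3\alpha}}$. Since $|(w,\chi f)_{1+\alpha}|\leq\|w\|_2\|\chi f\|_{2\alpha}$, estimate \eqref{eq:energy} with $\beta=1+\alpha$ yields
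\[
\big(\EE_t\|w_{t+\theta}\|_{1+\alpha}^2\big)^{1/2}\leq CR^{d/2-2\alpha}\theta^{1/4}I\leq C\ell^{-\alpha}\theta^{\frac14+\frac d4-\alpha}I .
\]
We apply Lemma \ref{lem:smoothing} with $\beta'=s-\alpha$, and use $H^{s-\alpha}\subset C^{1-3\alpha}$. This gives
\[
|w_t(x)-w_t(y)|\leq C\ell^{1-4\alpha}\,\theta^{\frac14+\frac d4-\alpha-\frac{d-8\alpha}{4(1-\alpha)}}I .
\]
By \eqref{eq:exponents}, the exponent of $\theta$ is at least $1/8$, and \eqref{eq:dyadic} follows.
\end{proof}

\section{The Hamilton--Jacobi equation and its decoupled form}\label{sec:HJ}

Fix a flow $m$ on a basis. To a pair $(u,Z)$ we associate
\[
b=-D_pH(\cdot,\nabla u,m),\qquad Zb=\sum_k(b,\sigma_k)_\cH Z^k,
\]
setting $b=0$ on the null set of $(t,\omega)$ where $u\notin H^{r+1}$. We consider \eqref{eq:linear} with $u_T=G(\cdot,m_T)$ and one of the two sources
\begin{align}
f&=-H(\cdot,\nabla u,m),\tag{HJ}\label{eq:HJ}\\
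f&=-H(\cdot,\nabla u,m)+Zb.\tag{D}\label{eq:D}
\end{align}
The first is the stochastic Hamilton--Jacobi--Bellman equation of \cite{Pe}. The second is its form after the feedback has been absorbed into the noise.

\subsection{Nonlinear estimates}

Let $\Phi$ be $H$ or one of its derivatives in $p$. We use the following form of Moser's inequality:
\begin{equation}\label{eq:moser}
\|\Phi(\cdot,v,m)\|_\beta\leq C(1+\|v\|_{L^\infty})^{d-1}(1+\|v\|_\beta),\qquad0<\beta\leq d .
\end{equation}
For $\beta=d$ it follows from the chain rule and the Gagliardo--Nirenberg inequality. For $\beta<d$, let $v_j$ be a smooth truncation of $v$ at frequency $2^j$. The $j$-th dyadic block of $\Phi(\cdot,v,m)$ has $L^2$ norm at most $C\|v-v_j\|_0+C2^{-jd}\|\Phi(\cdot,v_j,m)\|_d$. Multiplying by $2^{j\beta}$ and summing squares gives \eqref{eq:moser}.

For Theorem \ref{thm:main2} we also need the following hypothesis.

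\begin{assumption}\label{ass:lip}
The functions $G(x,m)$, $H(x,0,m)$, $D_pH(x,p,m)$ and each of their derivatives in $(x,p)$ are Lipschitz in $m$ for the norm $\|\cdot\|_{-d/2-1}$, uniformly in $(x,p)$.
\end{assumption}

It holds, for instance, in the example after Assumption \ref{ass} if $v$, $F$ and $G$ are smooth functions of $x$ and of convolutions of $m$ with smooth kernels.

\begin{lemma}\label{lem:nonlinear}
Let $f,f'$ be the sources associated with $(u,Z,m)$ and $(u',Z',m')$ at a fixed $(t,\omega)$, both by \eqref{eq:HJ} or both by \eqref{eq:D}. Suppose that $\|u\|_s,\|u'\|_s\leq M$. Then
\begin{equation}\label{eq:growth}
\|b\|_\cH\leq C_M(1+\sD_s(u,Z))^{1/4},\qquad\|f\|_{s-1/2}\leq C_M(1+\sD_s(u,Z))^{5/4}.
\end{equation}
Let $\delta>0$ satisfy $\|u-u'\|_{s-\alpha}\leq\delta$. Suppose either that $m=m'$, or that Assumption \ref{ass:lip} holds and $\|m-m'\|_{\alpha-s}\leq\delta$. Then
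\begin{equation}\label{eq:lipschitz}
\|f-f'\|_{s-1/2}\leq C_M\,\delta\,\sE^{5/4},
\end{equation}
where $\sE=1+\sD_s(u,Z)+\sD_s(u',Z')+\delta^{-1}\sD_{s-\alpha}(u-u',Z-Z')$.
\end{lemma}

\begin{proof}
Let $w$ be $u$, $u'$ or $(u-u')/\delta$. Interpolating between $H^{s-\alpha}$ and $H^{s+1-2\alpha}$, we find
\[
\|\nabla w\|_{L^\infty}\leq C\|w\|_{r+1}\leq C_M\sE^{5\alpha},\qquad\|w\|_{s+1/2}\leq C_M\sE^{1/2+2\alpha}.
\]
By \eqref{eq:moser}, $\|b\|_r\leq C_M\sE^{5d\alpha}$ and $\|H(\cdot,\nabla u,m)\|_{s-1/2}\leq C_M\sE$. For differences, write
\[
\Phi(\cdot,v,m)-\Phi(\cdot,v',m)=\int_0^1D_p\Phi\big(\cdot,v'+\lambda(v-v'),m\big)\dd\lambda\,(v-v'),
\]
and use \eqref{eq:moser} in the algebras $H^r$ and $H^{s-1/2}$. If $m\neq m'$, note that \eqref{eq:moser} also holds for $\delta^{-1}(\Phi(\cdot,\cdot,m)-\Phi(\cdot,\cdot,m'))$. We obtain
\[
\|b-b'\|_r\leq C_M\delta\,\sE^{5(d+1)\alpha},\qquad
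\|H(\cdot,\nabla u,m)-H(\cdot,\nabla u',m')\|_{s-1/2}\leq C_M\delta\,\sE^{1+5(d+1)\alpha}.
\]
Finally, $\|Zb\|_{s-1/2}\leq\|Z\|_{s-2\alpha}\|b\|_\cH$ and $5(d+1)\alpha\leq1/4$. This proves \eqref{eq:lipschitz}. Taking $(u',Z')=(u,Z)$ in the bounds above gives \eqref{eq:growth}.
\end{proof}

In particular, if $\tn{u,Z}<\infty$, both sources are admissible and $\pot{\|b\|_\cH}_4<\infty$. By Girsanov's theorem, $N-\int Zh\dd t$ is a local martingale under $\PP^h$. Together with Lemma \ref{lem:bmo}, this gives
\begin{equation}\label{eq:switch}
(u,Z)\text{ solves \eqref{eq:HJ} for }(\PP,W)\iff(u,Z)\text{ solves \eqref{eq:D} for }(\QQ,\tilde W),
\end{equation}
where $\QQ=\PP^{-b}$, or equivalently $\PP=\QQ^b$, and $\tilde W=W+\int b\dd t$.

\subsection{A priori bound and global solutions}

\begin{proposition}\label{prop:apriori}
There is a constant $M_0$ such that every solution of \eqref{eq:HJ} on an interval $[t_0,T]$, for any flow on any basis, satisfies $\tn{u,Z}\leq M_0$.
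\end{proposition}

\begin{proof}
Write $M=1+\tn{u,Z}$, $\sD=\sD_s(u,Z)$ and $f=-H(\cdot,\nabla u,m)$.

\emph{Step 1: maximum principle.} By Lemma \ref{lem:exist}, from any $(t,\mu)$ there is a trajectory with control $a=-\int_0^1D_pH(X,\lambda\nabla u(X),m)\dd\lambda$. Along it, $f-a\cdot\nabla u=-H(X,0,m)$. Lemma \ref{lem:duality} gives $|\brak{u_t,\mu}|\leq C$ for all atomless $\mu$, and so $\|u_t\|_{L^\infty}\leq C$.

\emph{Step 2: H\"older bound.} The quantity $\Lambda=1+\sup_t\esssup\|u_t\|_{C^{1-4\alpha}}$ is finite. Since $H^{s+1-\alpha}\subset C^{2-4\alpha}$, interpolation gives
\begin{equation}\label{eq:gradient}
\|\nabla u\|_{L^\infty}+\|f\|_{C^{3\alpha}}\leq C(1+\|u\|_{C^{1+3\alpha}})\leq C\Lambda(1+\sD)^{7\alpha}.
\end{equation}
Let $v$ solve \eqref{eq:linear} with terminal value $G(\cdot,m_T)$ and zero source. It is bounded in $H^s$ by \eqref{eq:linest}. The difference $w=u-v$ vanishes at time $T$, and $\|w\|_{C^{3\alpha}}\leq C\Lambda^{1/2}$ by Step 1 and interpolation.

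Fix $t$ and $\tau\leq1$, and let $\zeta(t')=1-(t'-t)/\tau$. On $[t,(t+\tau)\wedge T]$, the process $\zeta w$ solves \eqref{eq:linear} with zero terminal value and source $\zeta f+w/\tau$. Lemma \ref{lem:holder}, \eqref{eq:gradient} and Jensen's inequality yield
\[
\Lambda\leq C_1+C_1\tau^{1/8}\Lambda M^{7\alpha}+C_1\tau^{-1}\Lambda^{1/2}
\]
for some constant $C_1\geq1$. The choice $\tau=(2C_1M^{7\alpha})^{-8}$ gives $\Lambda\leq C\tau^{-2}\leq CM^{112\alpha}$.

\emph{Step 3: conclusion.} We have $\frac{s+1/2}{s+1-\alpha}\leq1-\frac1{4d}$. Interpolating with the $L^2$ bound from Step 1, we get $\|u\|_{s+1/2}\leq C(1+\sD)^{1-\frac1{4d}}$. By \eqref{eq:moser} and \eqref{eq:gradient},
\[
\|f\|_{s-1/2}\leq C\Lambda^d(1+\sD)^{1-\frac1{4d}+7d\alpha}.
\]
Now \eqref{eq:linest}, Jensen's inequality and Step 2 give $M\leq CM^{1-\frac1{4d}+119d\alpha}$. By \eqref{eq:exponents} the exponent is smaller than $1$, so $M\leq C$.
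\end{proof}

\begin{proposition}\label{prop:global}
For any flow on any basis, each of \eqref{eq:HJ} and \eqref{eq:D} has a unique solution on $[t_0,T]$. It satisfies $\tn{u,Z}\leq C$.
\end{proposition}

\begin{proof}
We use a fixed point in BMO norms, as is customary for quadratic backward equations \cite{Te}. On an interval of length $\tau$, H\"older's inequality gives
\[
\pot{Y^{5/4}}_{3/2}\leq\tau^{1/24}\pot Y_2^{5/4}.
\]
Take a terminal value $g$ with $\|g\|_s\leq M_1$, and consider the map sending $(u,Z)$ to the solution of \eqref{eq:linear} with the source associated with $(u,Z)$. Let $M=CM_1+1$, with $C$ from \eqref{eq:linest}. By \eqref{eq:growth}, the map preserves the ball $\tn{u,Z}\leq M$ if $\tau$ is small, depending only on $M_1$. By \eqref{eq:lipschitz} with $\delta=\tn{u-u',Z-Z'}$, its Lipschitz constant on this ball is at most $C_M\tau^{1/24}$. This gives local existence. The same estimate, applied on successive short intervals, shows that any two solutions coincide.

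Suppose that a solution has been constructed on $[t,T]$. For \eqref{eq:HJ}, Proposition \ref{prop:apriori} gives $\|u_t\|_s\leq M_0$. For \eqref{eq:D} the same bound holds by \eqref{eq:switch}, since it is insensitive to an equivalent change of measure. The solution can therefore be extended backward by steps of fixed length, and it reaches $t_0$ after a bounded number of steps. The norm is bounded on each step, so $\tn{u,Z}\leq C$.
\end{proof}

\section{Statements and proofs of the main results}\label{sec:main}

We can now make Theorem \ref{thm:informal} precise. The \emph{value function} of a flow $m$ is the component $u$ of the solution of \eqref{eq:HJ}.

\begin{theorem}\label{thm:main1}
Let $d\geq2$, $0<\alpha\leq1/(500d^2)$, $\eps>0$ and $T>0$. Let Assumption \ref{ass} hold and let $m_0\in\cP$ be atomless. Then there is a basis carrying an equilibrium from $m_0$. The law of $(W,m,u)$, where $u$ is the value function, is the same for all equilibria from $m_0$ on all bases. Moreover,
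\[
\EE\int_0^T\|u_t\|_{C^{2-3\alpha}}^2\dd t\leq C,
\]
and every optimal trajectory has control $a_t=-D_pH(X_t,\nabla u_t(X_t),m_t)$ almost everywhere.
\end{theorem}

\begin{proof}
\emph{Step 1: characterization of equilibria.} Let $m$ be any flow, and let $(u,Z)$ solve \eqref{eq:HJ}. The stated bound on $u$ follows from Proposition \ref{prop:global} and $H^{s+1-\alpha}\subset C^{2-3\alpha}$. By Lemma \ref{lem:duality}, the expected cost of a trajectory from $(0,m_0)$ is
\[
\EE\brak{u_0,m_0}+\bar\EE\int_0^T\Big(L(X,a,m)+a\cdot\nabla u(X)+H(X,\nabla u(X),m)\Big)\dd t .
\]
By \eqref{eq:fenchel}, the integral is nonnegative, and it vanishes exactly when $a=b(X)$ almost everywhere. Such trajectories exist by Lemma \ref{lem:exist}, so they are precisely the optimal ones. By (K3), they are free for $\QQ=\PP^{-b}$ and $\tilde W=W+\int b\dd t$. Let $\tilde S$ be the free flow of Proposition \ref{prop:twopoint} for this noise. We conclude that
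\begin{equation}\label{eq:char}
m\text{ is an equilibrium from }m_0\iff m_t=\tilde S_{0,t}m_0\text{ for all }t .
\end{equation}

\emph{Step 2: existence.} Denote the canonical basis by $(\QQ,\tilde W)$ and set $m^*_t=\tilde S_{0,t}m_0$. Let $(u^*,Z^*)$ solve \eqref{eq:D} for this flow, with feedback $b^*$. Put $\PP=\QQ^{b^*}$ and $W=\tilde W-\int b^*\dd t$. By \eqref{eq:switch}, $u^*$ is the value function of $m^*$ on the basis $(\PP,W)$. By \eqref{eq:char}, $m^*$ is an equilibrium.

\emph{Step 3: uniqueness.} Let $m$ be an equilibrium on any basis, and define $u,Z,b,\QQ,\tilde W$ as in Step 1. By \eqref{eq:char}, $m=m^*(\tilde W)$. By \eqref{eq:switch}, $(u,Z)$ solves \eqref{eq:D} for $(\QQ,\tilde W)$.

Under $\QQ$, conditioning a functional of $\tilde W$ on $\cF_t$ is the same as conditioning it on the past of $\tilde W$. Hence $(u^*(\tilde W),Z^*(\tilde W))$ solves the same equation on the same basis. Proposition \ref{prop:global} gives $u=u^*(\tilde W)$, and so $b=b^*(\tilde W)$. Thus $m$, $u$, the noise $W=\tilde W-\int b\dd t$ and the density of $\PP=\QQ^b$ are all fixed functionals of $\tilde W$. The law of $\tilde W$ under $\QQ$ is prescribed, so the law of $(W,m,u)$ under $\PP$ is the one obtained in Step 2.
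\end{proof}

\begin{theorem}\label{thm:main2}
In the setting of Theorem \ref{thm:main1}, suppose also that Assumption \ref{ass:lip} holds, and let $\beta=d/2+1-3\alpha$. There is a deterministic map $U:[0,T]\times\cP\to H^\beta$, independent of $m_0$, with
\[
\|U(t,\mu)-U(t,\mu')\|_\beta\leq C\|\mu-\mu'\|_{-\beta},
\]
such that every equilibrium from $m_0$ satisfies $u_t=U(t,m_t)$ almost surely for each $t$. Two equilibria from $m_0$ on the same basis coincide, and every such equilibrium is adapted to the completed filtration of $W$.
\end{theorem}

\begin{proof}
Note that $\beta=s-\alpha$.

\emph{Step 1: forward stability.} Let $m$ be the conditional law of a trajectory with atomless initial law and control $b(X)$, where $b$ is bounded and $\int\|b\|_\cH^2\dd t<\infty$. Conditioning It\^o's formula on $\cF_T$ gives
\begin{equation}\label{eq:FP}
\dd m=\Big(\frac c2\Delta m-\nabla\cdot(bm)\Big)\dd t+\sum_k\cB_km\dd W^k .
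\end{equation}
Let $(m',b')$ be a second such pair, and put $\rho=m-m'$. By Proposition \ref{prop:twopoint} i), $\rho$ is square integrable in $H^{1-\beta}$. It\^o's formula for the squared norm in the triple $H^{1-\beta}\subset H^{-\beta}\subset H^{-1-\beta}$ therefore applies \cite{KR}. We use \eqref{eq:fcoer}, Lemma \ref{lem:comm}, and the fact that finite measures embed in $H^{\alpha-\beta}$. This gives
\begin{equation}\label{eq:fstab}
\dd\|\rho\|_{-\beta}^2+\frac\kappa2\|\rho\|_{1-\alpha-\beta}^2\dd t\leq C\Big((1+\|b\|_\cH^2)\|\rho\|_{-\beta}^2+\brak{|b-b'|,m'}^2\Big)\dd t+\dd\mathcal M,
\end{equation}
where $\mathcal M$ is a continuous local martingale. Taking the supremum over $\|h\|_\cH\leq1$ in Lemma \ref{lem:comm} shows that $\dd[\mathcal M]\leq C\|\rho\|_{-\beta}^2\|\rho\|_{1-\alpha-\beta}^2\dd t$. When $b=b'=0$, the inequalities of Gr\"onwall and Burkholder--Davis--Gundy give
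\begin{equation}\label{eq:fsup}
\EE_t\sup_{[t,T]}\|\rho\|_{-\beta}^2\leq C\|\rho_t\|_{-\beta}^2 .
\end{equation}

\emph{Step 2: backward stability.} Let $m,m'$ be free flows on one basis, started from atomless laws at times $\leq t_0$. Let $(u,Z)$ and $(u',Z')$ be the corresponding solutions of \eqref{eq:D} on $[t_0,T]$, with sources $f,f'$, and put $w=u-u'$. We claim that
\begin{equation}\label{eq:bstab}
\|w_t\|_\beta\leq C\|\rho_t\|_{-\beta}\quad\text{almost surely, for each }t\in[t_0,T].
\end{equation}
Apply \eqref{eq:lipschitz} at each $(t,\omega)$ with $\delta=\|w\|_\beta+\|\rho\|_{-\beta}$, and write $\sE_0=1+\sD_s(u,Z)+\sD_s(u',Z')$. By interpolation and Young's inequality, for every $\lambda>0$,
\[
|(w,f-f')_\beta|\leq\|w\|_{\beta+1/2-\alpha}\|f-f'\|_{s-1/2}\leq C\delta^2\sE^{7/4}\leq\lambda\,\sD_\beta(w,Z-Z')^2+C_\lambda\delta^2\sE_0^{7/4}.
\]
If $\delta=0$, the left-hand side vanishes. For small $\lambda$, \eqref{eq:energy} becomes
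\[
\|w_t\|_\beta^2\leq C\,\EE_t\Big[\|w_{\bar t}\|_\beta^2+\int_t^{\bar t}\big(\|w\|_\beta^2+\|\rho\|_{-\beta}^2\big)\sE_0^{7/4}\dd t'\Big].
\]
Fix $\eta>0$. Set $V=\eta+\|\rho\|_{-\beta}^2$ and $\Theta(t)=\esssup\|w_t\|_\beta^2/V_t$, which is a bounded function. Let $\bar\Theta$ be its supremum on $[\bar t-\tau,\bar t]\subset[t_0,T]$. On this interval $\pot{\sE_0^{7/4}}_1\leq C\tau^{1/8}$. By Lemma \ref{lem:bmo} i) and \eqref{eq:fsup},
\[
\bar\Theta\leq C\Theta(\bar t)+C\tau^{1/8}(1+\bar\Theta).
\]
Assumption \ref{ass:lip} gives $\Theta(T)\leq C$. We fix $\tau$ small and iterate, which bounds $\Theta$ independently of $\eta$. Letting $\eta\to0$ proves \eqref{eq:bstab}.

\emph{Step 3: the map $U$.} For atomless $\mu$, solve \eqref{eq:D} on $[t,T]$ for the flow $S_{t,\cdot}\mu$, on the canonical basis of the increments after time $t$. The value of the solution at time $t$ is deterministic, and we call it $U(t,\mu)$. By \eqref{eq:bstab}, $U(t,\cdot)$ is Lipschitz, and it extends to $\cP$ by density.

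Let $m$ be an equilibrium. On the basis $(\QQ,\tilde W)$, it is a free flow and its value function solves \eqref{eq:D}. Comparing it with $\tilde S_{t,\cdot}\mu$ in \eqref{eq:bstab}, we get $\|u_t-U(t,\mu)\|_\beta\leq C\|m_t-\mu\|_{-\beta}$ almost surely. Letting $\mu$ run over a countable dense set gives $u_t=U(t,m_t)$.

\emph{Step 4: pathwise uniqueness.} Let $m,m'$ be equilibria from $m_0$ on the same basis. The kernel of $(1-\Delta)^{(1-\beta)/2}$ is positive, so $\brak{|v|,m'}\leq\|v\|_{\beta-1}\|m'\|_{1-\beta}$ for continuous $v$. Taking $v=\nabla(u-u')$ and using Step 3, we find
\[
\brak{|b-b'|,m'}\leq C(1+\|m'\|_{1-\beta})\|\rho\|_{-\beta}.
\]
The process $A_t=C\int_0^t(1+\|b\|_\cH^2+\|m'\|_{1-\beta}^2)\dd t'$ is finite. For $C$ large, \eqref{eq:fstab} shows that $e^{-A}\|\rho\|_{-\beta}^2$ is a nonnegative local supermartingale starting from $0$. Hence $m=m'$.

This argument uses only equation \eqref{eq:FP}, the identity $b_t=-D_pH(\cdot,\nabla U(t,m_t),m_t)$, and the integrability of $\|b\|_\cH^2$ and $\|m\|_{1-\beta}^2$. Following Yamada and Watanabe \cite{YW}, take two copies of $(m,b)$ that are conditionally independent given $W$. The $W^k$ remain Brownian motions for the joint filtration, and both copies have the three properties just listed. The copies therefore coincide, so $m$ is a function of $W$. Since $(m_t,W_{\cdot\wedge t})$ is independent of the later increments of $W$, the flow is adapted to $W$.
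\end{proof}

\section{On the role of the assumptions}\label{sec:remarks}

\begin{remark}[No noise]\label{rem:nonoise}
For $\eps=0$, uniqueness fails within Assumptions \ref{ass} and \ref{ass:lip}. Take $H=\sqrt{1+|p|^2}$ and $m_0$ uniform. Let $\bar m$ be the final distribution of a family of optimal paths for the terminal cost $\cos x_1$. Resting minimizes the running cost but is not optimal for almost any starting point, so $\theta=\int\cos y_1\dd\bar m(y)<0$. Choose a smooth $g$ with $g(0)=0$ and $g(\theta)=1$, and let $G(x,m)=g(\int\cos y_1\dd m(y))\cos x_1$. Then both resting and following those paths are equilibria.
\end{remark}

\begin{remark}[Atoms]
The condition on $m_0$ cannot be dropped. Take $m_0=\delta_x$, $H=\sqrt{1+|p|^2}$ and $G=0$, so that free trajectories are optimal. If a free trajectory $X$ is made part of the public information, then $m_t=\delta_{X_t}$ is an equilibrium. On the other hand, take a stable limit of free trajectories from atomless laws converging to $\delta_x$. As in Lemma \ref{lem:exist}, it is a free trajectory, and it inherits the bound of Proposition \ref{prop:twopoint} i). Its conditional law is a second equilibrium, because Dirac masses do not belong to $H^{3\alpha-d/2}$.
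\end{remark}

\begin{remark}[Open cases]
This remark is heuristic. The linear theory places $\nabla u$ in the Cameron--Martin space whenever $\alpha<1/3$, which we regard as the natural range of the method. Our smaller range comes from the nonlinear estimates of Section \ref{sec:HJ}.

For quadratic Hamiltonians there seems to be a real obstruction. If a player tracks a publicly known trajectory, the stationary equation in the relative position $z$ is approximately $|z|^{2\alpha}\Delta u=\frac12|\nabla u|^2$. It has the solution $u=\alpha^{-1}(d-2+2\alpha)|z|^{2\alpha}$, which is not in $H^s$ near the origin. This suggests that players with unbounded speed can merge at finite cost. We do not know whether uniqueness survives in that case.
\end{remark}

\end{document}
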